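\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\n}{\noindent}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Polynomial time randomness and differentiability]{Polynomial time randomness and differentiability in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

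\begin{abstract}
We determine how random a point of $\RR^n$ has to be for the classical differentiation theorems to hold there for all polynomial time computable functions.

\n 1. A point is polynomial time random if and only if every polynomial time Lipschitz function is differentiable at it. The same holds for functions that are nondecreasing in each variable, and for twice differentiability of convex functions.

\n 2. The harder direction is uniform. A martingale can be turned, in polynomial time, into one Lipschitz map to $\RR^n$ and one convex function that are singular wherever the martingale succeeds. At each scale the construction solves a small linear program, which is solvable because of the Monge--Amp\`ere equation.

\n 3. The other direction rests on a polynomial time differentiation theorem for measures.
\end{abstract}

\maketitle
\tableofcontents

\part{Polynomial time randomness in several variables}

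\section{Four equivalent conditions on a point}

Recall that a real is \emph{polynomial time random} if no polynomial time martingale succeeds on its binary expansion. Nies \cite{Blog,Nies} proved that these are precisely the reals at which all nondecreasing polynomial time computable functions are differentiable. The forward implication was found independently by Kawamura. This is the feasible form of a theorem of Brattka, Miller and Nies \cite{BMN} on computable randomness, whose version for Lipschitz functions of one variable is due to Freer, Kjos-Hanssen, Nies and Stephan \cite{FKNS}.

In several variables the corresponding classical results are Rademacher's theorem on Lipschitz functions and Alexandrov's theorem on convex functions. For computable functions, computable randomness suffices in both, by Galicki and Turetsky \cite{GT} and Galicki \cite{Gconvex}. Galicki \cite{Gmonotone} also characterised computable randomness by differentiability of monotone maps. In \cite{Gpoly} he showed that polynomial time Lipschitz functions on $\RR^n$ are differentiable at polynomial time random points.

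The converse of this last result is of a different nature. In one variable one integrates a bounded oscillating martingale. For $n\ge2$, a bounded vector-valued martingale usually does not come from a gradient. In fact some null set contains a point of differentiability of every Lipschitz map $\RR^n\to\RR^{n-1}$, by Preiss \cite{Preiss} and Preiss and Speight \cite{PS}. That every null set lies in the non-differentiability set of a Lipschitz map $\RR^n\to\RR^n$ is due to Alberti, Cs\"ornyei and Preiss \cite{ACP} for $n=2$, and was announced by Cs\"ornyei and Jones for larger $n$; see \cite{MP}. A related problem of Laczkovich was recently solved by G\'asp\'ar \cite{Gaspar}.

We show that the converse holds in polynomial time. The dimension $n\ge 1$ is fixed throughout, and the degrees of our polynomials depend on it.

\begin{theorem}\label{thm:main}
The following are equivalent for $z\in(0,1)^n$, where functions are real-valued with domain $[0,1]^n$.
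\begin{itemize}
\item[(i)] $z$ is polynomial time random.
\item[(ii)] Each polynomial time computable function that is nondecreasing in every variable is differentiable at $z$.
\item[(iii)] Each polynomial time computable Lipschitz function is differentiable at~$z$.
\item[(iv)] Each polynomial time computable convex function is twice differentiable at~$z$.
\end{itemize}
\end{theorem}

Twice differentiable means having a second order Taylor expansion with error $o(|x-z|^2)$. For $n=1$, (i)$\Leftrightarrow$(ii) is Nies' theorem. The implication (i)$\Rightarrow$(iii) is Galicki's, and we obtain a new proof of it. As far as we know, for $n\ge2$ the other five implications to and from (i) are new. Those leading to (i) come from the following uniform statement.

\begin{theorem}\label{thm:converse}
For each martingale $M$ there are a Lipschitz map $f\colon[0,1]^n\to\RR^n$ and a convex function $u\colon[0,1]^n\to\RR$, both computable in polynomial time with oracle $M$, with the following property. If $M$ succeeds at $z\in(0,1)^n$, then some partial derivative of $f$ fails to exist at $z$, and $u$ is not twice differentiable at $z$.
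\end{theorem}

Since $M$ is arbitrary, this also applies to larger resource bounds, and it contains the statement on null sets quoted above. What it adds is the time bound. By \cite{PS} the target $\RR^n$ cannot be lowered. We also obtain an analytic description of the null sets in Lutz's resource-bounded measure \cite{Lutz}.

\begin{corollary}\label{cor:sets}
The following are equivalent for $X\sub(0,1)^n$.
\begin{itemize}
\item[(a)] A single polynomial time martingale succeeds at every point of $X$.
\item[(b)] Some polynomial time computable Lipschitz map $[0,1]^n\to\RR^n$ is differentiable at no point of $X$.
\item[(c)] Some polynomial time computable convex function is twice differentiable at no point of $X$.
\end{itemize}
\end{corollary}

The idea for Theorem~\ref{thm:converse} is as follows. The first $k$ digits of $f(x)$ may depend on only polynomially many values of $M$. So we can neither transport the whole measure of $M$, nor search for the places where its capital is large. Instead we cut the scales into blocks of logarithmic length. For each block we add a local perturbation that multiplies the determinant of a positive definite matrix by the factor that $M$ gains on the block. If $M$ succeeds at $z$, the matrix must eventually become large near $z$. At that point the derivative has moved by a fixed amount, and we start afresh.

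Several ideas are borrowed. Turning capital into a Jacobian determinant is the idea behind Galicki's use of optimal transport \cite{Gmonotone}. The envelope in Lemma~\ref{lem:periodic} is the regularisation of Lasry and Lions \cite{LL}, and its contact set is used as in the Alexandrov--Bakelman--Pucci estimate. That a target of dimension $n$ leaves room for repeated perturbation goes back to \cite{ACP}. Part~3 uses shifted grids, as in Morayne and Solecki \cite{MS}, and a porosity argument from \cite{Blog,Nies}.

\section{Background on martingales}

Dyadic cubes are half-open. A cube of \emph{level} $k$ has side $2^{-k}$, and $Q_k(z)$ is the one containing $z$. A \emph{martingale} assigns to each dyadic $Q\sub[0,1)^n$ a positive rational $M(Q)$ that equals the average of $M$ over the $2^n$ children of $Q$. For a \emph{supermartingale}, $M(Q)$ is at least this average. We say that $M$ \emph{succeeds} at $z$ if $\sup_kM(Q_k(z))=\infty$. Running times are measured in terms of the level.

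A point is \emph{polynomial time random} if no polynomial time martingale succeeds at it. This is the usual notion applied to the interleaved binary expansions of the coordinates. Such a point has irrational coordinates. We use the following standard facts; see \cite{AM,FN,Lutz}.

\begin{fact}\label{fact:mart} \
\begin{itemize}
\item[(a)] Each polynomial time supermartingale is dominated by a polynomial time martingale.
\item[(b)] Given $M$, there is a martingale $M'$, computable in polynomial time from $M$, that tends to infinity wherever $M$ succeeds and satisfies $M'(Q')\ge M'(Q)-2$ for $Q'\sub Q$.
\item[(c)] For each $d$, some polynomial time martingale succeeds at every point where a martingale computable in time $O(k^d)$ succeeds.
\end{itemize}
\end{fact}

For (b), bet a working capital in proportion to $M$, and set aside all but $1$ whenever it exceeds $2$.

A function on $[0,1]^n$ is \emph{polynomial time computable} if it has a polynomial modulus of continuity, and its value at a dyadic point can be found to within $2^{-k}$ in time polynomial in $k$ and the length of the point \cite{Ko}. With an oracle $M$, the time may also be polynomial in the lengths of the answers.

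We write $\lambda$ for Lebesgue measure and $\|\cdot\|$ for the operator norm. Symmetric matrices are ordered as quadratic forms, and
\[\K=\{X\colon X\text{ is symmetric and }0\le X\le I\}.\]
The letter $C$ denotes constants that depend only on $n$, and so do the constants in the $O$-notation of Part~2. Periodic means $\ZZ^n$-periodic.

\part{From a martingale to a function}

\section{Two lemmas on Hessians}

We use the solvability of the Monge--Amp\`ere equation on the torus.

\begin{theorem}[Li {\cite[Thm.\ 2.2]{Li}}; see also {\cite[Section 3]{LiLu}}]\label{thm:Li}
Let $P$ be positive definite, and let $w$ be a smooth positive periodic function with mean $1$. There is a smooth periodic $v_0$ such that $P+D^2v_0>0$ and $\det(P+D^2v_0)=w\det P$.
\end{theorem}

The first lemma caps the Hessian of this solution. Its bound does not depend on~$P$, which matters because our matrices will be close to singular.

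\begin{lemma}\label{lem:periodic}
Let $P,w$ be as above, with $P<I$. Suppose that
\[\Bigl|\int_{[0,1]^n}(w-1)\zeta\Bigr|\le h\Lip(\zeta)\]
for each periodic Lipschitz function $\zeta$. Then there is a periodic $v\in C^{1,1}$ with $|v|\le Ch^{1/(n+2)}$ such that, for almost every $x$, the matrix $H=P+D^2v(x)$ lies in $\K$ and satisfies
\[\det H\ge w(x)\det P\qquad\text{or}\qquad\tr H\ge1.\]
\end{lemma}

\begin{proof}
Take $v_0$ from Theorem~\ref{thm:Li} with mean $0$, and let $\alpha=\sup|v_0|$. On a line in direction $e_i$, the function $\partial_iv_0$ vanishes in every unit interval and has derivative at least $-1$. So $|\partial_iv_0|\le1$. Hence $\Lip(v_0)\le\sqrt n$ and $\alpha\le n/2$.

For $t\in[0,1]$ let $H_t=P+tD^2v_0$, so that $H_t\ge(1-t)P$. For a unit vector $\xi$, the number $\langle\cof(H_t)\xi,\xi\rangle$ is the determinant of the form $H_t$ restricted to $\xi^\perp$. It is therefore at least
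\[(1-t)^{n-1}\det P\,\langle P^{-1}\xi,\xi\rangle\ge(1-t)^{n-1}\det P.\]
The cofactor matrix of a Hessian is divergence free. Integrating by parts on the torus gives
\begin{align*}
\det P\int v_0(1-w)&=-\int_0^1\!\!\int v_0\,\tr\bigl(\cof(H_t)D^2v_0\bigr)\,dx\,dt\\
&=\int_0^1\!\!\int\langle\cof(H_t)\nabla v_0,\nabla v_0\rangle\,dx\,dt\ \ge\ \frac{\det P}{n}\int|\nabla v_0|^2 .
\end{align*}
By the hypothesis and Poincar\'e's inequality, $\int v_0^2\le Ch$. Since $|v_0|\ge\alpha/2$ on some ball of radius $\alpha/(2n)$, we obtain $\alpha\le Ch^{1/(n+2)}$.

Now let
\[U(x)=\tfrac12\langle Px,x\rangle+v_0(x),\qquad q(x)=\tfrac12\langle(I-P)x,x\rangle,\qquad g=\tfrac12|x|^2-U=q-v_0 .\]
Let $g^{**}$ be the convex envelope of $g$, and put $v=q-g^{**}$. Taking envelopes commutes with translations and with adding affine functions, so $v$ is periodic. From $q-\alpha\le g^{**}\le g\le q+\alpha$ we get $|v|\le\alpha$.

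The Legendre transform of $g$ is
\[g^*(y)=\tfrac12|y|^2+\sup_\xi\bigl(U(y+\xi)-\tfrac12|\xi|^2\bigr).\]
The supremum is finite because $P<I$, and it is convex in $y$ because $U$ is convex. So $g^*$ is $1$-strongly convex, and $\nabla g^{**}$ is $1$-Lipschitz. Thus $H=I-D^2g^{**}\in\K$ almost everywhere.

At almost every point where $g^{**}=g$, the two functions have the same Hessian. There $H=D^2U$, so $\det H=w\det P$. Suppose instead that $g^{**}(x)<g(x)$. Since $g$ grows superlinearly, $g^{**}$ is affine on a segment with $x$ in its relative interior. If $D^2g^{**}(x)$ exists, it is therefore singular. So $H$ has the eigenvalue $1$, and $\tr H\ge1$.
\end{proof}

The alternative in Lemma~\ref{lem:periodic} is not a convex condition. Nonetheless it survives averaging.

\begin{lemma}\label{lem:hull}
Let $d,t>0$. Suppose that $X$ is a convex combination of matrices $Y\ge0$, each satisfying $\det Y\ge d$ or $\tr Y\ge t$. Then $\det X\ge d$ or $\|X\|\ge t/n$.
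\end{lemma}

\begin{proof}
Otherwise choose $\eta>0$ so that $Z=X+\eta I$ satisfies $\det Z\le d$ and $\|Z\|\le t/n$. We have $\tr(Z^{-1}X)<n$. On the other hand,
\[\tr(Z^{-1}Y)\ge\max\bigl\{n(\det Y/\det Z)^{1/n},\ \tr Y/\|Z\|\bigr\}\ge n\]
for each $Y$ in the combination, a contradiction.
\end{proof}

\section{One block of bets is handled by a linear program}

In this section $m,a,b,N$ are powers of $2$. Let $\D(N)$ be the set of dyadic cubes of side $1/N$ in $[0,1)^n$. Let $\Gamma_m$ be the set of symmetric matrices $X$ with $0<X<I$ whose entries are multiples of $1/(2nm)$. Its size is polynomial in $m$.

For $X\in\K$ and $m\ge4$, obtain $X^\sharp$ from $(1-2/m)X+I/m$ by rounding each entry to the nearest such multiple. The rounding error has norm at most $1/(4m)$. Hence
\begin{equation}\label{eq:round}
X^\sharp\in\Gamma_m,\qquad X^\sharp\ge(1-2/m)X,\qquad\|X^\sharp-X\|\le2/m.
\end{equation}
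Call $x\in[0,1)^n$ \emph{central} if, for each $i$, we have $x_i\in[1/m,1-1/m)$ and the fractional part of $bx_i$ lies in $[1/b,1-1/b)$. If $N\ge b^2$ and $b\ge m$, the central points form a union of cubes from $\D(N)$, which we also call central.

\begin{lemma}\label{lem:step}
There are a constant $m_*\ge8n$ and an algorithm as follows. The input consists of
\begin{itemize}
\item numbers $m\ge m_*$, $a\ge m^{4n+8}$, $b\ge a$ and $N\ge b^{10}$;
\item a rational symmetric matrix $P$ with $0<P<I$;
\item a positive rational-valued function $w$ that is constant on each cube of $\D(b)$ and has mean $1$ on each cube of $\D(a)$.
\end{itemize}
The algorithm runs in time polynomial in $N$ and the length of the input. It returns a piecewise polynomial $C^2$ function $v$ with support in $(0,1)^n$, and matrices $P_R\in\Gamma_m$ for $R\in\D(N)$, such that
\begin{itemize}
\item[(a)] $|v|+|\nabla v|\le C/m$;
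\item[(b)] $\|P+D^2v(x)-P_R\|\le C/m$ for $x\in R$;
\item[(c)] if $R$ is central, then $\|P_R\|\ge\frac1{4n}$ or $\det P_R\ge(1-\frac{4n}m)\,w(R)\det P$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\beta$ be the $n$-fold tensor product of the centred cubic B-spline. It is $C^2$, has a Lipschitz Hessian, and is supported in $[-2,2]^n$. For each quadratic polynomial $q$, the function $\sum_{\gamma\in\ZZ^n}q(\gamma)\beta(x-\gamma)$ differs from $q$ by a constant. We look for $v$ of the form
\begin{equation}\label{eq:spline}
v(x)=\sum_{\gamma\in\{3,\dots,b^3-3\}^n}c_\gamma\,\beta(b^3x-\gamma),\qquad|c_\gamma|\le1.
\end{equation}
The Hessian of any such function is $Cb^9$-Lipschitz.

\head{The program.} Let $y_R$ be the centre of $R\in\D(N)$. If $R$ is not central, let $\Gamma(R)=\Gamma_m$. If $R$ is central, let
\[\Gamma(R)=\{X\in\Gamma_m\colon\det X\ge(1-2/m)^nw(R)\det P\ \text{ or }\ \tr X\ge1/2\}.\]
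The unknowns are the $c_\gamma\in[-1,1]$ and, for each $R$, the weights of a convex combination $X_R$ of members of $\Gamma(R)$. We require that all entries of
\[\nabla v(y_R)\qquad\text{and}\qquad P+D^2v(y_R)-X_R\]
have absolute value at most $C_1/m$. Here $C_1$ is an integer depending only on $n$, chosen below. This is a system of rational linear inequalities of polynomial size. If it has a solution, one can be found in polynomial time \cite{Kh}.

Given a solution, let $P_R=X_R^\sharp$. On $R$ the Hessian of $v$ varies by at most $Cb^9/N\le C/m$, which gives (b). In particular $D^2v$ is bounded by a constant, so $|\nabla v|\le C/m$ everywhere. This gives (a), because $v$ vanishes on the boundary. For central $R$, Lemma~\ref{lem:hull} shows that $\|X_R\|\ge1/(2n)$ or $\det X_R\ge(1-2/m)^nw(R)\det P$. Now (c) follows from \eqref{eq:round}.

\head{The program has a solution.} Extend $w$ periodically. Let $\rho$ be a standard mollifier of radius $1/(4b^2)$, and let $w_1=w*\rho$. Since $w$ has mean $1$ on cubes of side $1/a$, the function $w_1$ satisfies the hypothesis of Lemma~\ref{lem:periodic} with $h=\sqrt n/a$. Let $v_1$ be the resulting function. Then $|v_1|\le Cm^{-4}$ and $\|D^2v_1\|\le1$. By Taylor's formula, $|\nabla v_1|\le Cm^{-2}$.

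The function $v_2=v_1*\rho$ obeys the same bounds. Also $\|D^3v_2\|\le Cb^2$, and $P+D^2v_2\in\K$ everywhere. If $x$ is central, then $w_1$ equals $w(x)$ on the ball of radius $1/(4b^2)$ about $x$. So $P+D^2v_2(x)$ lies in the convex hull of the compact set
\begin{equation}\label{eq:target}
\{X\in\K\colon\det X\ge w(x)\det P\ \text{ or }\ \tr X\ge1\}.
\end{equation}

Take a smooth $\chi$ with $0\le\chi\le1$ that vanishes outside $[\frac1{4m},1-\frac1{4m}]^n$, equals $1$ on $[\frac1{2m},1-\frac1{2m}]^n$, and has $\|D^i\chi\|\le Cm^i$ for $i\le3$. For $v_3=\chi v_2$ we have
\[|v_3|+|\nabla v_3|\le C/m,\qquad\|D^2v_3-\chi D^2v_2\|\le C/m,\qquad\|D^3v_3\|\le Cb^2.\]

Finally let $v$ be given by \eqref{eq:spline} with $c_\gamma=v_3(\gamma/b^3)$. These coefficients lie in $[-1,1]$ if $m_*$ is large, and $v_3$ vanishes at all omitted nodes. The second order Taylor remainder of $v_3$ at a point $x$ is $O(b^2b^{-9})$ at the boundedly many nodes that affect $v$ near $x$. By the property of $\beta$ noted above, the first and second derivatives of $v$ and $v_3$ therefore differ by $O(b^6b^{-7})=O(1/m)$.

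Thus $\nabla v=O(1/m)$, and $P+D^2v(y_R)$ is within $C/m$ of
\[Y_R=(1-\chi(y_R))P+\chi(y_R)\bigl(P+D^2v_2(y_R)\bigr)\in\K.\]
If $R$ is not central, take $X_R=Y_R^\sharp$. If $R$ is central, then $\chi(y_R)=1$, and $Y_R$ is a convex combination of matrices $X$ from \eqref{eq:target}. Replace each $X$ by $X^\sharp\in\Gamma(R)$ to obtain $X_R$. This solves the program for a suitable $C_1$.
\end{proof}

\section{Functions that are singular wherever a martingale succeeds}

We prove Theorem~\ref{thm:converse}. By Fact~\ref{fact:mart}(b) we may assume that $M$ tends to infinity wherever it succeeds.

\subsection{Construction}

Let $p=4n+8$ and $r=10(p+1)$. Let $m_j$ be the least power of $2$ that is at least $(j+j_*)^2$, and put
\[\ell_0=1,\qquad\ell_{j+1}=\ell_j/m_j,\qquad\eps=\sum_j1/m_j.\]
We take the constant $j_*$ so large that $m_0\ge m_*$, that $m_{j+p+1}\le m_j^2$ for all $j$, and that $\eps$ is small in terms of $n$. The dyadic cubes of side $\ell_j$ form \emph{generation} $j$, and $Q^j(z)$ is the one containing $z$.

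To \emph{run the algorithm} on a cube $Q$ of generation $j$ with a matrix $P$, rescale $Q$ to the unit cube and apply Lemma~\ref{lem:step} with
\begin{gather*}
m=m_j,\qquad a=\ell_j/\ell_{j+p},\qquad b=\ell_j/\ell_{j+p+1},\qquad N=\ell_j/\ell_{j+r},\\
w(x)=w_j(x):=M(Q^{j+p+1}(x))/M(Q^{j+p}(x)).
\end{gather*}
The hypotheses hold because the $m_j$ are nondecreasing. We obtain a matrix for each subcube of generation $j+r$. We also obtain the function
\[v_Q(x)=\ell_j^2\,v\bigl((x-x_Q)/\ell_j\bigr),\]
where $x_Q$ is the least corner of $Q$. It is supported in the interior of $Q$, and
\begin{equation}\label{eq:small}
|v_Q|\le C\ell_j^2/m_j,\qquad|\nabla v_Q|\le C\ell_j/m_j.
\end{equation}
The output becomes usable only $r$ generations later. So we interleave $r$ chains of runs, one for each residue class.

\head{Rounds.} Along each point $z$ we divide the generations into rounds and define matrices $P_j$. All the data for generation $j$ will depend only on $Q^j(z)$. A round also carries matrices $B,S$ with
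\begin{equation}\label{eq:BS}
\|B\|\le1,\qquad\|B^{-1}\|\le2,\qquad S\in\K.
\end{equation}
The first round starts at generation $0$, with $B=I$ and $S=0$. A round starting at generation $s$ proceeds as follows.

\begin{itemize}
\item[1.] Let $P_j=I/m_j$ for $s\le j<s+r$.
\item[2.] For $j=s,s+1,\dots$, as long as $\|P_j\|<1/(4n)$, declare $Q=Q^j(z)$ \emph{active} and put $B_Q=B$. Run the algorithm on $Q$ with $P_j$. Let $P_{j+r}$ be the matrix returned for $Q^{j+r}(z)$.
\item[3.] If we reach $t$ with $\|P_t\|\ge1/(4n)$, the cubes $Q^t(z),\dots,Q^{t+r-1}(z)$ are inactive. The next round starts at $s'=t+r$.
\end{itemize}

Within a round write $\bar P_j=\frac1r(P_j+\dots+P_{j+r-1})\in\K$. In Step~3 the matrix $\bar P_t$ has been defined. We choose the matrices $B',S'$ of the next round so that they satisfy \eqref{eq:BS} and
\begin{equation}\label{eq:reset}
\|B(\bar P_t-S)+B'S'\|\le4/m_{s'}.
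\end{equation}

To see that this is possible, note that $\|B(\bar P_t-S)\|\le1$. By polar decomposition this matrix has the form $-OS_0$ with $O$ orthogonal and $S_0\in\K$. With $m=m_{s'}$, take $S'=S_0^\sharp$, and round the entries of $(1-1/m)O$ to multiples of $1/(2nm)$ to get $B'$. There are only polynomially many pairs of matrices with such entries in $[-1,1]$. The construction searches through them and takes the first pair satisfying \eqref{eq:BS} and \eqref{eq:reset}.

Summing over the active cubes, let
\[u^\circ=\sum_Qv_Q,\qquad f^\circ=\frac1r\sum_QB_Q\nabla v_Q.\]
For these and later series, a subscript $j$ denotes the partial sum over generations less than $j$.

\head{Points near the faces.} A subcube of generation $j+1$ is \emph{outer} if it touches the boundary of the cube of generation $j$ containing it. Call $z$ \emph{regular} if only finitely many $Q^j(z)$ are outer. Irregular points are handled by functions of one variable, in the spirit of \cite{FKNS}.

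For an interval $J$ of generation $j$, let $\psi_J$ be the $C^1$ function vanishing outside $J$ whose second derivative is $1$ on the two outer subintervals, and $-2/(m_j-2)$ on the rest of $J$. It exists because this second derivative has mean $0$ and is symmetric about the midpoint. It obeys the bounds \eqref{eq:small}. Summing over the intervals of all generations, let
\[\Psi=\sum_J\psi_J,\qquad\varphi=\sum_J\sigma_J\psi_J'.\]
The signs are chosen recursively. If $L_J$ is the slope of $\varphi_j$ on $J$, then $\sigma_J=-1$ when $L_J\ge0$, and $\sigma_J=1$ otherwise.

Passing to an outer subinterval changes $L_J$ by $1$, in the direction of $0$. Passing to any other subinterval changes it by $2/(m_j-2)$. So $|L_J|\le1+C\eps$, and $\varphi$ is Lipschitz. Later terms vanish at the endpoints of $J$, so $L_J$ is also the slope of $\varphi$ across $J$.

The required functions are
\[f(x)=\tfrac1{10}f^\circ(x)+\bigl(\varphi(x_1),\dots,\varphi(x_n)\bigr),\qquad u(x)=|x|^2+u^\circ(x)+\sum_i\Psi(x_i).\]

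\subsection{Verification}

\begin{claim}\label{cl:track} \
\begin{itemize}
\item[(i)] $\|Df_j^\circ\|\le2$ and $D^2u_j^\circ\ge-C\eps I$ everywhere.
\item[(ii)] Suppose a round with matrices $B,S$ starts at generation $s$ along $z$, after $e$ completed rounds. Then on all of $Q^s(z)$ we have
\[\|Df_s^\circ+BS\|\le C\eps,\qquad\Delta u_s^\circ\ge e/(4n)-C\eps.\]
\item[(iii)] For consecutive rounds, $\|B'S'-BS\|\ge1/(10nr)$.
\end{itemize}
\end{claim}

\begin{proof}
Fix a point $x$ and a round along $x$ starting at $s$. If $Q=Q^i(x)$ is active, then $D^2v_Q(x)=P_{i+r}-P_i+O(1/m_i)$ by Lemma~\ref{lem:step}(b). The initial matrices are $O(1/m_s)$. So if generations $s,\dots,j-1$ are active, where $j>s$, telescoping gives
\[\sum_{i=s}^{j-1}D^2v_{Q^i(x)}(x)=r\bar P_j+O\Bigl(\sum_{i=s}^{j-1}1/m_i\Bigr).\]
Up to this error, the round has so far added $r\bar P_j\ge0$ to the Hessian of $u^\circ$, and $B\bar P_j$ to the derivative of $f^\circ$. The errors from all rounds and from \eqref{eq:reset} add up to at most $C\eps$.

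By induction on the rounds, the derivative of the partial sum of $f^\circ$ at $x$ is within $C\eps$ of $-BS$ at the start of a round, and within $C\eps$ of $B(\bar P_j-S)$ during it. These matrices have norm at most $1$. This proves (i).

A completed round satisfies $\tr(r\bar P_t)\ge\|r\bar P_t\|\ge\|P_t\|\ge1/(4n)$. All points of $Q^s(z)$ have the same history up to generation $s$, so (ii) follows. For (iii), use \eqref{eq:reset} and $\|B\bar P_t\|\ge1/(8nr)$.
\end{proof}

Hence $f^\circ$ is $2$-Lipschitz, and $f$ is Lipschitz. Since $\Psi_j''\ge-C\eps$, the partial sums $u_j$ (which include the term $|x|^2$) are convex. So $u$ is convex. It is Lipschitz by \eqref{eq:small}.

\begin{claim}\label{cl:rounds}
If $z$ is regular and $M$ succeeds at $z$, then every round along $z$ ends.
\end{claim}

\begin{proof}
Suppose some round does not end. For large $j$, neither $Q^{j+1}(z)$ nor $Q^{j+p+2}(z)$ is outer. Since $b\ge m_{j+p+1}$, the point $z$ is then central for the run on $Q^j(z)$. Also $\|P_{j+r}\|<1/(4n)$. So Lemma~\ref{lem:step}(c) applies with its second alternative. For the positive numbers $d_j=\det P_j\cdots\det P_{j+r-1}$ it gives
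\[d_{j+1}\ge\Bigl(1-\frac{4n}{m_j}\Bigr)\frac{M(Q^{j+p+1}(z))}{M(Q^{j+p}(z))}\,d_j.\]
As $\sum1/m_j<\infty$ and $M(Q^j(z))\to\infty$, we get $d_j\to\infty$. But $d_j\le1$.
\end{proof}

\begin{claim}
If $M$ succeeds at $z$, then some partial derivative of $f$ fails to exist at $z$.
\end{claim}

\begin{proof}
Consider the segment through $z$ in direction $e_i$ that joins two opposite faces of $Q^j(z)$. Let $\Sigma_{i,j}\in\RR^n$ be the slope of $f$ across it. If $\partial_if(z)$ exists, then $\Sigma_{i,j}$ converges as $j\to\infty$. The contribution of the terms $\varphi$ to $\Sigma_{i,j}$ is $L_Je_i$, where $J$ is the interval of generation $j$ containing $z_i$.

\n\emph{Case 1: $z$ is irregular.} For some $i$, the number $L_J$ jumps by $1$ infinitely often. The contribution of $f^\circ/10$ has norm at most $1/5$. So $\Sigma_{i,j}$ diverges.

\n\emph{Case 2: $z$ is regular.} Now $L_J$ converges for each $i$. By Claim~\ref{cl:rounds} there are infinitely many rounds. Let one start at $s$, with matrices $B,S$. The terms of $f^\circ$ of generation at least $s$ vanish on the boundary of $Q^s(z)$. So by Claim~\ref{cl:track}(ii),
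\[\Sigma_{i,s}=-\tfrac1{10}BSe_i+L_Je_i+O(\eps).\]
If all partial derivatives existed, the matrices $BS$ of late rounds would lie within $C\eps$ of each other. For small $\eps$ this contradicts Claim~\ref{cl:track}(iii).
\end{proof}

\begin{claim}
If $M$ succeeds at $z$, then $u$ is not twice differentiable at $z$.
\end{claim}

\begin{proof}
Let $\Lambda_j$ be the essential infimum of $\Delta u_j$ on $Q^j(z)$. These numbers are unbounded. For regular $z$ this follows from Claims~\ref{cl:track}(ii) and~\ref{cl:rounds}. For irregular $z$, it holds because each outer interval containing $z_i$ adds $1$ to $\Psi_j''$ there, while all negative contributions total at most $C\eps$.

Suppose $u$ is twice differentiable at $z$. By \eqref{eq:small}, $|u-u_j|\le C\ell_j^2$. So there are an affine function $A$ and a constant $K$ with $|u_j-A|\le K\ell_j^2$ on $Q^j(z)$ for all large $j$. Rescale a fixed smooth bump function to a function $\zeta\ge0$ supported in the interior of this cube. Then
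\[\Lambda_j\int\zeta\le\int(u_j-A)\Delta\zeta\le CK\int\zeta,\]
a contradiction.
\end{proof}

It remains to check the running time. By \eqref{eq:small}, to evaluate $f$ and $u$ at $x$ to within $2^{-k}$ we need only the cubes $Q^j(x)$ with $j\le k+C$. The run on $Q^j(x)$ has $N$ polynomial in $j$, and it reads polynomially many values of $M$, at levels polynomial in $j$. The matrices $P_j,B,S$ have entries with $O(\log(j+j_*))$ bits, so lengths do not compound from one run to the next. The numbers $L_J$ are sums of $j$ short rationals. This completes the proof of Theorem~\ref{thm:converse}.\qed

\part{From a function to a martingale}

\section{Feasible measures have a density at each random point}

The derivatives of nondecreasing and convex functions are measures. We cannot expect to compute their values on dyadic cubes, because mass may lie very close to the faces. A weaker form of access is enough.

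A \emph{box} is a product of open intervals with rational endpoints. For a box $V$, let $V^\delta$ be obtained by removing length $\delta$ from both ends of each interval.

\begin{definition}
A locally finite Borel measure $\mu$ on $(0,1)^n$ is \emph{feasible} if there is an algorithm as follows. It is given a box $V$ with closure in $(0,1)^n$, a rational $\delta>0$, and an integer $N\ge 1$ with $\operatorname{diam}V\le N\delta$. In time polynomial in $N$ and the length of the input, it returns a rational $\hat a$ such that
\[\mu(V^\delta)-e\le\hat a\le\mu(V)+e,\qquad\text{where }e=\mu(V)/N+2^{-N}.\]
\end{definition}

\begin{theorem}\label{thm:measure}
Let $\mu$ be feasible and let $z$ be polynomial time random. Define $\mu_k(E)=2^{kn}\mu(z+2^{-k}E)$. Then $\mu_k$ converges vaguely to $c\lambda$ for some finite $c\ge0$.
\end{theorem}

By a \emph{grid} we mean the translate of all dyadic cubes of $\RR^n$ by a fixed rational vector. A point is \emph{random for the grid} if no polynomial time martingale on the subcubes of one of its cubes succeeds there. In the next two lemmas $z\in(0,1)^n$ is random for a given grid, and $Q_k(z)$ refers to that grid.

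\begin{lemma}\label{lem:conv}
Let $S\ge0$ be a rational-valued polynomial time function on the subcubes of some $Q_{k_0}(z)$, where $k_0\ge2$. Suppose that the average of $S$ over the children of a level $k$ cube $Q$ is at most $(1+C/k^2)S(Q)+C/k^2$. Then there is a finite $c$ such that for each $K\ge0$ we have $S(Q)\to c$ as $k\to\infty$, uniformly over the level $k$ cubes $Q\sub Q_{k-K}(z)$.
\end{lemma}

\begin{proof}
We may take $C$ to be a positive integer. The function
\[\widetilde S(Q)=\Bigl(S(Q)+\frac C{k-1}\Bigr)\prod_{k_0\le i<k}(1+C/i^2)^{-1}\]
is a polynomial time supermartingale. So it is bounded along $z$. If it crossed a rational interval upwards infinitely often, then betting in proportion to $\widetilde S$ during upcrossings, and abstaining otherwise, would succeed at $z$. Hence $S(Q_k(z))$ has a finite limit $c$.

Suppose the conclusion fails for some $K\ge1$. Then there is a rational interval with $c$ in its interior such that, for infinitely many $k$, some level $k$ cube $Q\sub Q_{k-K}(z)$ has $S(Q)$ outside the interval. Call cubes with such a value \emph{bad}. Infinitely many of these $k$ lie in one residue class modulo $K$.

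For large $k$ in this class, bet as follows. If a cube of level $k-K$ has a bad subcube of level $k$, take half the capital of the first such subcube and share it among the other subcubes of that level. Since $Q_k(z)$ is not bad for large $k$, this strategy never loses along $z$. It gains a fixed factor infinitely often, a contradiction.
\end{proof}

Write $(1-\eta)Q$ for the cube concentric with $Q$ whose side is scaled by $1-\eta$.

\begin{lemma}\label{lem:grid}
Let $\mu$ be feasible. There is a finite $c$ such that for each $K\ge0$ and $\eta\in(0,1)$, for all large $k$ and all level $k$ cubes $Q\sub Q_{k-K}(z)$,
\[\mu((1-\eta)Q)\le(c+\eta)\lambda(Q)\qquad\text{and}\qquad\mu(Q)\ge(c-\eta)\lambda(Q).\]
\end{lemma}

\begin{proof}
Let $E_i$ be the open set of points at distance less than $2^{-i}i^{-2}$ from the faces of the level $i$ cubes. Apply Lemma~\ref{lem:conv} to the function $\sum_{2\le i<k}\lambda(E_i\cap Q)/\lambda(Q)$, where $k$ is the level of $Q$. It shows that $z$ lies in only finitely many $E_i$. Choose $k_0\ge n+3$ so that $z\notin E_i$ for $i\ge k_0$, and so that $Q_{k_0}(z)$ has its closure in $(0,1)^n$.

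\head{Discarding the mass near the faces.} Let $\delta_k=2^{-k}k^{-4}$. For subcubes $Q$ of $Q_{k_0}(z)$ we define boxes $W(Q)\sub V(Q)\sub Q$ and rationals $a(Q)\ge\mu(W(Q))$. If $Q$ has level $k$, we always put $W(Q)=V(Q)^{\delta_k}$.

For $Q=Q_{k_0}(z)$, let $V(Q)$ be its interior, and let $a(Q)$ be any rational above $\mu(Q)$. For a cube $Q$ of level $k>k_0$ with parent $Q^+$, let $V(Q)=W(Q^+)\cap\operatorname{int}Q$. Let $\hat a$ be the output for $V(Q)$, $\delta_k$ and $N=k^5$. Put
\[a(Q)=\hat a+a(Q^+)/N+2^{-N}.\]
Since $\mu(V(Q))\le\mu(W(Q^+))\le a(Q^+)$, we obtain
\begin{equation}\label{eq:sandwich}
\mu(W(Q))\le a(Q)\le\mu(V(Q))+2a(Q^+)/N+2^{1-N}.
\end{equation}
The boxes $V(Q)$ for the children of $Q^+$ are disjoint subsets of $W(Q^+)$. So $S(Q)=a(Q)/\lambda(Q)$ satisfies the hypothesis of Lemma~\ref{lem:conv}. Let $c$ be its limit.

The lower bound on $\mu(Q)$ now follows from \eqref{eq:sandwich}. For the upper bound it suffices to show that $(1-\eta)Q\sub W(Q)$ when $k$ is large.

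\head{Little is discarded near $z$.} We have $\sum_{l\ge i}\delta_l\le2\delta_i$. So $W(Q)$ contains each point of $Q$ whose distance from the boundary of the level $i$ ancestor of $Q$ exceeds $2\delta_i$, for all $i\in[k_0,k]$.

Let $x\in(1-\eta)Q$ and fix such an $i$. If $2\delta_i<\eta2^{-k-1}$, the condition on $x$ is clear. Otherwise $2^{-k}\le4\cdot2^{-i}i^{-4}/\eta$. For large $k$ this implies
\[\sqrt n\,2^{K-k}\le\tfrac12\,2^{-i}i^{-2}.\]
Indeed, for $i$ beyond a bound depending on $K$ and $\eta$ it follows from the previous inequality, and for the finitely many other $i$ it holds once $k$ is large. Thus $|x-z|\le\frac122^{-i}i^{-2}$. As $z\notin E_i$, the ancestor is $Q_i(z)$, and $x$ has distance at least $\frac122^{-i}i^{-2}>2\delta_i$ from its boundary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
First we show that $z$ is random for every grid. Otherwise a polynomial time martingale $M$ for some grid, with the property in Fact~\ref{fact:mart}(b), succeeds at $z$. The weights $M(Q)\lambda(Q)$ define a measure on the branches of the tree of cubes. Let $\mu_M$ be its image in $\RR^n$, restricted to $(0,1)^n$.

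This measure is feasible: add up the weights of the cubes, of one side length between $\delta/4$ and $\delta/2$, whose closures meet $V^\delta$. The coordinates of $z$ are irrational, so $z$ is interior to the cubes containing it. By Fact~\ref{fact:mart}(b), for each $\Lambda$ we therefore have $\mu_M\ge\Lambda\lambda$ on a neighbourhood of $z$. This contradicts Lemma~\ref{lem:grid} for the standard grid.

Now let $q=2n+1$. Consider the $q$ grids shifted by $(\tau/q)(1,\dots,1)$ for $0\le\tau<q$. Let $c_\tau$ be their constants for $\mu$ from Lemma~\ref{lem:grid}. Call $\tau$ \emph{good for $(x,k)$} if $x$ has distance at least $2^{-k}/(2q)$ from the faces of the level $k$ cubes of grid $\tau$.

Since $q$ is odd, parallel level $k$ faces of different grids are at least $2^{-k}/q$ apart. So each coordinate of $x$ excludes at most one $\tau$. Hence for any two pairs $(x,k)$ and $(x',k')$, some $\tau$ is good for both.

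Fix $\rho>0$, and choose $K$ with $2^K>2q\rho$. Given $|y|<\rho$ and $i\ge0$, take $\tau$ good for both $(z,k-K)$ and $(z+2^{-k}y,k+i)$. In this grid, the level $k+i$ cube containing $z+2^{-k}y$ lies in $Q_{k-K}(z)$. By Lemma~\ref{lem:grid} with $\eta=1/(2q)$, for large $k$,
\[\mu_k\bigl(B(y,2^{-i}/(4q))\bigr)\le(1+\max_\tau c_\tau)\,2^{-in}.\]
So the $\mu_k$ are locally uniformly bounded, and each vague limit $\mu_\infty$ of a subsequence is absolutely continuous.

Refine the subsequence so that a fixed $\tau$ is good for $(z,k-K)$, and the cubes $2^k(Q_{k-K}(z)-z)$ of that grid converge to a cube $Q_\infty\supseteq B(0,\rho)$. Faces are $\mu_\infty$-null. So by Lemma~\ref{lem:grid}, each cube obtained from $Q_\infty$ by repeated halving has $\mu_\infty$-measure $c_\tau$ times its volume.

Since $\rho$ was arbitrary, $\mu_\infty$ is a multiple of $\lambda$. Lemma~\ref{lem:grid} for the standard cubes $Q_k(z)$ shows that the multiple is $c_0$. It does not depend on the subsequence.
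\end{proof}

\section{Nondecreasing functions and convex functions}

Let $g\colon[0,1]^n\to\RR$ be polynomial time computable. We treat two cases together.
\begin{itemize}
\item If $g$ is nondecreasing in each variable, let $d=1$ and $\nu=\sum_i\partial_ig$. Consider the measures $\nu$ and $\nu+\partial_ig$.
\item If $g$ is convex, let $d=2$ and $\nu=\Delta g$. Consider the measures $\nu$ and $\nu+\partial_e^2g$, where $e$ is of the form $e_i$ or $e_i+e_l$.
\end{itemize}
Each measure considered is at least $\nu\ge0$. It has the form $\mathcal Lg$, for a homogeneous differential operator $\mathcal L$ of order $d$ with integer coefficients.

\begin{lemma}\label{lem:local}
Let $R$ be a cube of side $h$, and let $R^*$ be the concentric cube of side $8nh$. If $R^*\sub(0,1)^n$, then there is an affine function $A$ with
\[|g-A|\le Ch^{d-n}\nu(R^*)\quad\text{on }R.\]
For $d=2$, any affine function supporting $g$ at the centre of $R$ will do.
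\end{lemma}

\begin{proof}
Let $y$ be the centre and $\mathbf 1=(1,\dots,1)$. For $d=1$, let $\rho$ be a mollifier of radius $h$, and let $G(t)=(g*\rho)(y+t\mathbf 1)$. By monotonicity, $G(-2h)\le g\le G(2h)$ on $R$. On $[-2h,2h]$ we have $G'(t)=(\nu*\rho)(y+t\mathbf 1)\le Ch^{-n}\nu(R^*)$.

For $d=2$, subtract the supporting function, so that $g\ge0=g(y)$. Let $G(t)$ be the mean of $g$ over the sphere of radius $t$ about $y$. Then $G$ is convex and $G(0)=0$. By the divergence theorem, for almost every $t\le 2\sqrt n\,h$,
\[G(t)\le tG'(t)\le Ct^{2-n}\nu(R^*).\]
Choose such a $t\ge\sqrt n\,h$. Since $g$ is nonnegative and subharmonic, Poisson's formula gives $g\le CG(t)$ on $B(y,t/2)\supseteq R$.
\end{proof}

\begin{lemma}\label{lem:feasible}
Each of the measures $\mu=\mathcal Lg$ above is feasible.
\end{lemma}

\begin{proof}
Let $V,\delta,N$ be given. If $V^\delta$ is empty, return $0$. Otherwise take a product $\zeta$ of piecewise polynomial $C^2$ cutoffs such that $0\le\zeta\le1$, $\zeta=1$ on $V^\delta$, $\zeta=0$ outside $V^{\delta/2}$, and $|\mathcal L\zeta|\le C\delta^{-d}$. The number
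\[\int\zeta\,d\mu=(-1)^d\int g\,\mathcal L\zeta\]
lies between $\mu(V^\delta)$ and $\mu(V)$.

Let $h$ be a power of $2$ comparable to $\delta/(C_2N)$, where $C_2$ is a large constant. Let $g_h$ be the piecewise multilinear interpolant of $g$ on the lattice $h\ZZ^n$. Interpolation fixes affine functions and does not increase the supremum norm on a cell. So Lemma~\ref{lem:local} bounds $|g-g_h|$ by $Ch^{d-n}\nu(R^*)$ on each cell $R$ that meets the support of $\zeta$. These cubes $R^*$ lie in $V$ and have bounded overlap. Hence
\[\Bigl|\int(g-g_h)\,\mathcal L\zeta\Bigr|\le C(h/\delta)^d\,\nu(V)\le\mu(V)/N.\]
Only $O(N^{2n})$ cells are involved. So $\int g_h\,\mathcal L\zeta$ can be computed to within $2^{-N}$ in polynomial time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose $z$ is polynomial time random. By Lemma~\ref{lem:feasible} and Theorem~\ref{thm:measure}, the rescalings at $z$ of each partial derivative of $g$ of order $d$ converge vaguely to a multiple of $\lambda$.

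\n(i)$\Rightarrow$(ii). Let $g_k(y)=2^k(g(z+2^{-k}y)-g(z))$. Then $\nabla g_k$ converges vaguely to $\xi\lambda$ for some $\xi\in\RR^n$. For a mollifier $\rho$ of radius $\eta$, the gradient of $g_k*\rho$ converges to $\xi$ locally uniformly. By monotonicity,
\[(g_k*\rho)(y-\eta\mathbf 1)\le g_k(y)\le(g_k*\rho)(y+\eta\mathbf 1).\]
Comparing these bounds at $y$ and at $0$ gives $|g_k(y)-\xi\cdot y|\le C|\xi|\eta+o(1)$, uniformly for $|y|\le1$. As $\eta$ is arbitrary, $g$ is differentiable at $z$.

\n(i)$\Rightarrow$(iv). Let $\xi$ be a subgradient of $g$ at $z$, and let
\[g_k(y)=4^k\bigl(g(z+2^{-k}y)-g(z)-2^{-k}\xi\cdot y\bigr).\]
The Hessians of the $g_k$ converge vaguely to $H\lambda$ for some matrix $H$. By Lemma~\ref{lem:local} these convex functions are locally uniformly bounded, so they form a precompact family for locally uniform convergence. Any limit has Hessian $H$, is nonnegative, and vanishes at $0$. So it equals $\frac12\langle Hy,y\rangle$. Thus $g$ is twice differentiable at $z$.

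\n(ii)$\Rightarrow$(iii). A Lipschitz function becomes nondecreasing in each variable after adding a large integer multiple of $\sum_ix_i$.

\n(iii)$\Rightarrow$(i) and (iv)$\Rightarrow$(i). If a polynomial time martingale succeeds at $z$, apply Theorem~\ref{thm:converse}. Some component of $f$ refutes (iii), and $u$ refutes (iv).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sets}]
Theorem~\ref{thm:converse} gives (a)$\Rightarrow$(b) and (a)$\Rightarrow$(c). For the converses, fix the function. All martingales on the standard grid used in Part~3 run in time $O(k^D)$, for an exponent $D$ that depends only on $n$ and on the time bound for the function. The data that depend on $z$, such as $k_0$, $K$ and the rational thresholds, affect only the constant factor. So at each singular point some martingale with this time bound succeeds. Now apply Fact~\ref{fact:mart}(c).
\end{proof}

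For small rational $t>0$, the map $x+tf(x)$ from Theorem~\ref{thm:converse} is monotone in the sense of \cite{Gmonotone}. This gives one half of a polynomial time version of the theorem proved there. We leave the other half open.

\begin{question}
Is every polynomial time computable monotone map $[0,1]^n\to\RR^n$ differentiable at each polynomial time random point?
\end{question}

\end{document}
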